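\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
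\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{The optimal threshold for degrees of curves on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subseteq\PP^{n+r}$ be a very general complete intersection of dimension $n\ge 2$ and multidegree $(d_1,\dots,d_r)$. We show that $\deg X$ divides the degree of every curve on $X$ as soon as all $d_i\ge 1+(2n-1)/r$, and that this bound is best possible for every $n$ and $r$. This determines the optimal constant in a theorem of Chen, Church and Zhao, and answers their question on divisibility. In dimension at most four we find all multidegrees for which the conclusion holds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
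\tableofcontents

\section{Introduction}

A general linear space of the right dimension meets a projective variety $X$ in a curve of degree $\deg X$. If $X$ is a general complete intersection, how large must the degrees of its equations be to exclude curves of smaller degree? They must at least be large enough to exclude lines. We show that the optimal uniform bound on the degrees is exactly the one imposed by lines. Above this bound, the degree of every curve on a very general $X$ is even a multiple of $\deg X$.

\subsection*{Degrees of curves}

Let $X\subseteq \PP^{n+r}$ be a general complete intersection of dimension $n$ and multidegree $(d_1,\dots,d_r)$. Chen, Church and Zhao \cite[Theorem A]{CCZ24} proved that curves on $X$ have degree at least $\prod_i(d_i-2n+2)$ when all $d_i\ge 2n-1$. They obtained the sharp bound $d_1\cdots d_r$ when all $d_i\ge N(n,r)$, with
\[ N(n,r)=2^{27r(n+r)^2}(n+r)^{6(n+r)} .\]
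They also asked whether $d_1\cdots d_r$ divides the degree of every curve when $X$ is very general and the $d_i$ are large \cite[\S 6.4]{CCZ24}.

Throughout the paper we put
\[ d\coloneqq\min_i d_i,\qquad t\coloneqq\#\{i\mid d_i=d\},\qquad \delta\coloneqq rd-t=\sum_{i=1}^r\min(d_i-1,\,d). \]

\begin{Lthm}\label{thm:A}
Let $X\subseteq\PP^{n+r}$ be a complete intersection of dimension $n\ge1$ whose multidegree satisfies $\delta\ge 2n-1$. This holds in particular if
\[ d_1,\dots,d_r\ \ge\ 1+\frac{2n-1}{r}. \]
If $X$ is very general, then every curve $C\subseteq X$ satisfies
\[ d_1\cdots d_r\ \mid\ \deg C .\]
If $X$ is general, then every curve $C\subseteq X$ satisfies $\deg C\ge d_1\cdots d_r$.
\end{Lthm}

Thus the threshold \emph{decreases} with the codimension. It equals $2n$ for $r=1$ and $n+1$ for $r=2$, and for $r\ge 2n-1$ all degrees $d_i\ge2$ are allowed.

For surfaces, the hypothesis $\delta\ge3$ gives exactly the range of the Noether--Lefschetz theorem, once linear equations are discarded. For hypersurfaces in $\PP^4$ the divisibility statement is the degree conjecture of Griffiths and Harris \cite{GH85}, and for hypersurfaces of any dimension it is \cite[Conjecture 2]{Pau22}. Koll\'ar \cite{Kol92} obtained divisibility results by specializing to generic projections. Building on these, Paulsen \cite{Pau22} proved the hypersurface statement for a set of degrees of positive density, all prime to $n!$. His theorem is an ingredient of the sharp bound in \cite{CCZ24}. The inequality $\deg C\ge d$ on general hypersurfaces of degree $d\ge2n$ is due to Wu \cite{Wu90} for $n=3$, and to Chen and Yang \cite{CY25} for all $n$. These authors also show that the curves of degree $d$ are plane sections.

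\subsection*{Sharpness}

Our second result is a converse to Theorem~\ref{thm:A}.

\begin{Lthm}\label{thm:B}
Let $n\ge2$ and $d_1,\dots,d_r\ge2$. Assume one of the following:
\begin{enumerate}[label=\normalfont(\alph*)]
\item the $d_i$ differ from each other by at most one;
\item $d=2$ and $t\le5$;
\item $n\le4$.
\end{enumerate}
If $\delta\le 2n-2$, then a general complete intersection $X\subseteq\PP^{n+r}$ of multidegree $(d_1,\dots,d_r)$ contains a curve of degree less than $\deg X$. Consequently, for all $n\ge2$ and $r\ge1$, the smallest possible constant in \cite[Theorem A]{CCZ24} is
\[ N(n,r)\ =\ 1+\Big\lceil\frac{2n-1}{r}\Big\rceil .\]
\end{Lthm}

In case (a), the two theorems say that $\deg X$ divides the degree of every curve on a very general $X$ if and only if $X$ contains no line. For arbitrary multidegrees the absence of lines is not enough. A general threefold of type $(2,e)$ with $e\ge5$ has no lines, but it contains plane curves of degree $e$. We do not know whether the condition $\delta\ge2n-1$ is necessary for every multidegree with $d\ge 2$ when $n\ge5$; see \S\ref{sec:questions}.

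\subsection*{Arbitrary ambient varieties}

We deduce Theorem~\ref{thm:A} from a statement that holds in any smooth ambient variety and also bounds the exceptional locus.

\begin{Lthm}\label{thm:C}
Let $P$ be a smooth projective variety of dimension $n+r$, with $n,r\ge 1$. Let $\mathcal O(1)$ be a very ample line bundle on $P$ with first Chern class $h$, and put $B=\bigoplus_{i=1}^rH^0(P,\mathcal O(d_i))$. For $F\in B$ outside a countable union of closed subvarieties of codimension at least $\delta-2n+2$, every curve $C$ in the zero locus of $F$ satisfies
\[ [C]\ \in\ d_1\cdots d_r\,h^r\cdot H^{2n-2}(P,\Z). \]
\end{Lthm}

This is an integral statement in the spirit of Nori's connectivity theorem \cite{Nor93}, which concerns rational cohomology. The role of lines in the effective form of Nori's theorem was pointed out by Paranjape \cite{Par94} and Voisin \cite{Voi02}. In \S\ref{sec:subvarieties} we give a consequence for subvarieties of higher dimension, which applies to many Fano hypersurfaces.

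\subsection*{Sketch of proofs and outline of the paper}

As in Nori's work, we consider a family of curves over an arbitrary base $W\to B$. We have no control over the ramification of this map. We encode it in a constructible complex $\cQ$ on $B$, of which only three properties are used. It is invariant under scaling the equations, its stalk at $0$ vanishes, and it satisfies a local Lefschetz theorem. The family of curves has a cohomology class with coefficients in $\cQ$. Divisibility follows if this class vanishes on equations that are multiples of powers of a linear form.

Degenerations to reducible equations are central to \cite{GH85} and \cite{CCZ24}. Here we factor the whole column of equations as a product of matrices,
\[ F\ =\ G\,D_0\,u_0\,D_1\,u_1\cdots D_{d-1}\,u_{d-1}\,M .\]
The $D_j$ are diagonal matrices containing $\delta$ linear forms in total, the $u_j$ are constant invertible matrices, $M$ is a column of linear forms, and the diagonal matrix $G$ supplies the remaining degrees. We take the iterated residue of our class along the $\delta$ linear forms in the $D_j$. Because the class comes from algebraic curves, the residue is concentrated where these forms and the entries of $M$ have infinitely many common zeros. That locus has codimension at least $2(\delta-n+1)$, while the relevant cohomological degree is $\delta$. The codimension exceeds the degree precisely when $\delta\ge2n-1$.

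Where $s$ of the linear forms vanish identically, this count falls short by $s$. The matrices $u_j$ are there to make up the difference (Proposition~\ref{prop:gain}), and this is what yields the optimal dependence on $r$. Once the residue is known to vanish, we set all $u_j=1$. On that locus taking the residue is an isomorphism.

Section~\ref{sec:sheaves} collects the sheaf theory. In \S\ref{sec:class} we construct $\cQ$ and prove the criterion for divisibility. Section~\ref{sec:factor} contains the residue argument and the proof of Theorem~\ref{thm:C}. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in \S\ref{sec:projective}, and \S\ref{sec:complements} gives complements and questions.

\subsection*{Conventions}

The ground field is $\CC$. Varieties are integral, and a \emph{curve} is a projective variety of dimension one. Sheaves are sheaves of abelian groups in the classical topology, and morphisms of complexes are taken in the derived category unless stated otherwise. If $Z$ is a locally closed subset of a space, $\Z_Z$ is the constant sheaf on $Z$ extended by zero. For closed $Z$, the sheaves of local cohomology of a complex $\cF$ along $Z$ are $\cH^i_Z(\cF)=\cH^i(R\underline\Gamma_Z\cF)$.

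\section{Residues and local cohomology}\label{sec:sheaves}

\subsection{Conic complexes and residues}

A complex on the total space of a vector bundle $\sigma\colon T\to T_0$ is \emph{conic} if its cohomology sheaves are constant along the orbits of $\mathbb R_{>0}$. For a bounded conic complex $\cF$, restriction to the zero section gives an isomorphism
\begin{equation}\label{eq:conic}
R\sigma_*\cF\ \cong\ \cF|_{T_0}
\end{equation}
by \cite[Proposition 3.7.5]{KS90}.

Let $Z_\alpha$ be closed subsets of a space $T$, indexed by a finite ordered set $J$. Write $Z_I=\bigcap_{\alpha\in I}Z_\alpha$, with $Z_\emptyset=T$, and $T^\circ=T\setminus\bigcup_\alpha Z_\alpha$. The tensor product of the complexes $[\Z_T\to\Z_{Z_\alpha}]$ gives an exact sequence
\begin{equation}\label{eq:cech}
0\to\Z_{T^\circ}\to\Z_T\to\bigoplus_{|I|=1}\Z_{Z_I}\to\bigoplus_{|I|=2}\Z_{Z_I}\to\cdots\to\Z_{Z_J}\to0 .
\end{equation}
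It is split on stalks, so it stays exact after tensoring with any sheaf $\cG$. The inclusion of the last term into this resolution defines a morphism
\[ \partial\colon\ \cG\otimes\Z_{Z_J}[-|J|]\longrightarrow\cG\otimes\Z_{T^\circ}. \]
We refer to composition with $\partial$ as \emph{taking the residue}.

\begin{lemma}\label{lem:residue}
Let $T=\bigoplus_{\alpha\in J}T_\alpha$ be a direct sum of vector bundles over a variety $T_0$. Suppose that $Z_\alpha$ is the preimage of a closed subset of $T_\alpha$, and that $\cG$ is pulled back from $T_0$. Let $\cF$ be a bounded complex on $T$. Suppose that, for each $\alpha$, it is conic for the scaling of $T_\alpha$ and restricts to zero on the locus where the $T_\alpha$-coordinate vanishes. Then taking the residue is an isomorphism
\[ \Ext^i(\cG\otimes\Z_{T^\circ},\cF)\ \xrightarrow{\ \sim\ }\ \Ext^{i+|J|}(\cG\otimes\Z_{Z_J},\cF). \]
\end{lemma}

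\begin{proof}
By \eqref{eq:cech}, it suffices to show that $\RHom(\cG\otimes\Z_{Z_I},\cF)=0$ for $I\ne J$. Choose $\alpha\notin I$, and let $\sigma$ be the projection that forgets the $T_\alpha$-coordinate. Then $\cG\otimes\Z_{Z_I}$ is a pullback under $\sigma$, and $R\sigma_*\cF=0$ by \eqref{eq:conic}. The claim follows by adjunction.
\end{proof}

\subsection{Depth}

\begin{defn}
Let $\cF$ be a bounded constructible complex on a smooth variety $T$, and let $\epsilon\ge0$ be an integer. We say that $\cF$ has \emph{defect at most $\epsilon$} if
\[ \cH^i_Z(\cF\otimes^L\FF_p)=0\qquad\text{for } i<\codim Z-\epsilon, \]
for every prime $p$ and every Zariski closed subset $Z\subseteq T$.
\end{defn}

In terms of the perverse $t$-structure, the condition says that $\cF\otimes^L\FF_p\in{}^{\mathrm p}D^{\ge\dim T-\epsilon}$ for all $p$; see \cite[\S\S10.2--10.3]{KS90}. Part (a) of the next lemma is a standard sheaf-theoretic form of the local Lefschetz theorem (compare \cite{HL90}). It is important for us that it needs no transversality.

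\begin{lemma}\label{lem:depth}
Suppose that $\cF$ has defect at most $\epsilon$.
\begin{enumerate}[label=\normalfont(\alph*)]
\item For every morphism $\psi\colon T'\to T$ of smooth varieties, $\psi^*\cF$ has defect at most $\epsilon$.
\item If a sheaf $\cG$ vanishes outside a Zariski closed set $Z$, then $\Ext^i(\cG,\cF)=0$ for $i<\codim Z-\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Factor $\psi$ through its graph. Smooth pullback, shifted by the relative dimension, is $t$-exact. Since the assertion is local, it remains to treat the inclusion $\iota$ of a smooth divisor. The inclusion $j$ of its complement is affine, so $j_!$ is $t$-exact with field coefficients (\cite[Corollaire 4.1.3]{BBD82}; see \cite[\S10.3]{KS90} for the classical topology). Put $\cF_p=\cF\otimes^L\FF_p$. In the triangle
\[ j_!j^*\cF_p\to\cF_p\to\iota_*\iota^*\cF_p \]
the first two terms lie in ${}^{\mathrm p}D^{\ge\dim T-\epsilon}$. Hence the third lies in ${}^{\mathrm p}D^{\ge\dim T-1-\epsilon}$, as required.

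(b) The stalks of $\cH^i_Z(\cF)$ are finitely generated, and $\cH^i_Z(\cF)/p$ injects into $\cH^i_Z(\cF_p)$ for every $p$. So $R\underline\Gamma_Z\cF$ is concentrated in degrees $\ge\codim Z-\epsilon$. Now use $\RHom(\cG,\cF)=\RHom(\cG,R\underline\Gamma_Z\cF)$.
\end{proof}

\section{The class of a family of curves}\label{sec:class}

Let $P$ and $B$ be as in Theorem~\ref{thm:C}, and put $m=\dim P=n+r$. Let $\cX\subseteq B\times P$ be the universal zero locus. For any base $T$ we write $\pi\colon T\times P\to T$ for the projection. We shall use without comment the duality isomorphism
\[ \Hom(\cG,\pi^*\cF[2m-2])\ =\ \Hom(R\pi_*\cG,\cF[-2]), \]
which is compatible with base change in $T$.

\begin{situation}\label{sit}
Let $W$ be an irreducible component, with its reduced structure, of the relative Hilbert scheme of one-dimensional subschemes of $\cX\to B$. Let $f\colon W\to B$ be the structure map, which is proper, and put $\epsilon=\codim f(W)$. Let $\cC\subseteq W\times P$ be the universal subscheme. By flatness, the one-cycles of its fibers all have the same class $[C]\in H^{2m-2}(P,\Z)$.
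\end{situation}

We remain in this situation until the end of \S\ref{sec:factor}.

\subsection{The coefficient complex}

Let $W^\circ\subseteq W$ be the dense open set of smooth points at which the differential of $f$ has rank $\dim f(W)$, and let $g=f|_{W^\circ}$. Put
\[ \cR\coloneqq Rg_*\Z,\qquad K\coloneqq R\Gamma(W^\circ,\Z)=R\Gamma(B,\cR). \]
We also write $K$ for the constant complex with value $K$ on any space. Adjunction gives a morphism $K\to\cR$ on $B$, and we define $\cQ$ by the triangle
\begin{equation}\label{eq:triangle}
K\longrightarrow\cR\longrightarrow\cQ\longrightarrow K[1].
\end{equation}
The torus $(\CC^*)^r$ acts on $B$ by scaling the $r$ equations.

\begin{lemma}\label{lem:Q}
The cohomology sheaves of $\cQ$ are locally constant along the orbits of $(\CC^*)^r$. The stalk $\cQ_0$ at the origin is zero, and $\cQ$ has defect at most $\epsilon$.
\end{lemma}

\begin{proof}
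The torus is connected, so it preserves the component $W$, and hence $W^\circ$. Thus $\cR$ is equivariant, which gives the first assertion. By \eqref{eq:conic} the map $K\to\cR_0$ is an isomorphism, so $\cQ_0=0$.

Let $Z\subseteq B$ be closed of codimension $c$. All nonempty fibers of $g$ have dimension $\dim W-\dim f(W)$, so $g^{-1}(Z)$ has codimension at least $c-\epsilon$ in the smooth variety $W^\circ$. Therefore
\[ R\underline\Gamma_Z(\cR\otimes^L\FF_p)=Rg_*R\underline\Gamma_{g^{-1}(Z)}\FF_p \]
lies in degrees $\ge c-\epsilon$. Next, $R\underline\Gamma_Z(K[1]\otimes^L\FF_p)$ lies in degrees $\ge2c-1$, and $2c-1\ge c-\epsilon$ unless $c=\epsilon=0$. In that case it remains to see that
\[ \cH^{-1}(\cQ\otimes^L\FF_p)=\ker(\FF_p\to g_*\FF_p) \]
vanishes. This holds because $g$ has dense image.
\end{proof}

\subsection{The cycle class}

The cycle class of $\cC|_{W^\circ}$ is an element
\[ \xi\ \in\ H^{2m-2}_{\cX\times_BW^\circ}(W^\circ\times P,\Z)\ =\ H^{2m-2}_{\cX}(B\times P,\pi^*\cR)\ =\ \Hom(R\pi_*\Z_\cX,\cR[-2]). \]
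This class is supported on $\cC$, so it comes from a morphism $R\pi_*\Z_\cC|_{W^\circ}\to\Z[-2]$. The fibers of $\cC\to W$ have dimension one, so $R\pi_*\Z_\cC$ lies in degrees $\le2$ and the morphism factors through $(R^2\pi_*\Z_\cC)|_{W^\circ}[-2]$. By adjunction for $W^\circ\subseteq W$, the morphism $\xi$ is therefore a composite
\begin{equation}\label{eq:factor}
R\pi_*\Z_\cX\longrightarrow Rf_*R\pi_*\Z_\cC\longrightarrow Rf_*(R^2\pi_*\Z_\cC)[-2]\longrightarrow\cR[-2],
\end{equation}
in which the first two arrows are restriction and truncation.

\subsection{A criterion for divisibility}

For $z\in P$ and $e\ge0$, put
\[ V_e(z)\coloneqq H^0(P,\mathcal O(e))\otimes\mathcal O(-e)|_z . \]
These spaces form a vector bundle over $P$. An element of $V_e(z)$ has a zero locus in $P$, and its value at $z$ itself is a complex number. Choose a \emph{continuous} section $z\mapsto\ell_z\in V_1(z)$ with $\ell_z(z)=1$.

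Let $E$ be the total space of $\bigoplus_i\mathcal O(d_i)$, with zero section $P\subseteq E$. Define a continuous, fiberwise linear map
\[ \nu\colon E\to B,\qquad\nu(z,v)=(v_1\ell_z^{d_1},\dots,v_r\ell_z^{d_r}). \]
The value of $\nu(z,v)$ at $z$ is $v$. Hence the preimage of $\cX$ under $(z,v)\mapsto(\nu(z,v),z)$ is the zero section, and $\xi$ pulls back to a class $\xi_E\in H_P^{2m-2}(E,\nu^*\cR)$.

\begin{proposition}\label{prop:criterion}
If $\xi_E$ maps to zero in $H^{2m-2}_P(E,\nu^*\cQ)$, then $[C]\in d_1\cdots d_r\,h^r\cdot H^{2n-2}(P,\Z)$.
\end{proposition}

\begin{proof}
By \eqref{eq:triangle}, the class $\xi_E$ lifts to some $\widetilde\xi\in H_P^{2m-2}(E,K)$. Let
\[ \gamma\in H^{2m-2}(P,K)=H^{2m-2}(W^\circ\times P,\Z) \]
be the class of $\cC|_{W^\circ}$. After forgetting supports, $\xi$ is the image of $\gamma$ in $H^{2m-2}(B\times P,\pi^*\cR)$. Hence, after forgetting supports, $\xi_E$ is the image of $\gamma$ under
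\[ H^{2m-2}(P,K)=H^{2m-2}(E,K)\longrightarrow H^{2m-2}(E,\nu^*\cR). \]
This map is an isomorphism by \eqref{eq:conic}, because $\nu^*\cQ$ is conic and vanishes on the zero section. So $\widetilde\xi$ maps to $\gamma$ in $H^{2m-2}(E,K)$.

Restriction to a point of $W^\circ$ is a morphism $K\to\Z$ that sends $\gamma$ to $[C]$. It follows that $[C]$ lies in the image of $H_P^{2m-2}(E,\Z)\to H^{2m-2}(P,\Z)$. By the Thom isomorphism this image is $c_r(E)\cdot H^{2n-2}(P,\Z)$, and $c_r(E)=d_1\cdots d_r\,h^r$.
\end{proof}

\section{Factoring the equations}\label{sec:factor}

\subsection{The family}

Put $e_i=\max(d_i-d-1,0)$, and consider the index set
\[ J\coloneqq\{(j,i)\mid 1\le j\le d-1,\ 1\le i\le r\}\ \cup\ \{(0,i)\mid d_i>d\}. \]
It has $\delta$ elements. Let $A$ be the smooth variety whose points consist of
\begin{itemize}
\item a point $z\in P$;
\item elements $L_\alpha\in V_1(z)$ for $\alpha\in J$, elements $G_i\in V_{e_i}(z)$ for $1\le i\le r$, and an element $M\in E_z\otimes V_1(z)$;
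\item automorphisms $u_0,\dots,u_{d-1}\in\GL(E_z)$.
\end{itemize}
Let $\rho\colon A\to Y$ be the map that forgets the $u_j$, so that $Y$ is a vector bundle over $P$.

We view $M$ as a column of $r$ linear forms, using the decomposition $E_z=\bigoplus_i\mathcal O(d_i)|_z$. Let $G$ be the diagonal matrix with entries $G_i$. Let $D_j$ be the diagonal matrix whose $i$-th entry is $L_{(j,i)}$ if $(j,i)\in J$, and $1$ otherwise. The $i$-th entry of
\begin{equation}\label{eq:phi}
\phi\ \coloneqq\ G\,D_0\,u_0\,D_1\,u_1\cdots D_{d-1}\,u_{d-1}\,M
\end{equation}
lies in $\mathcal O(d_i)|_z\otimes V_{d_i}(z)=H^0(P,\mathcal O(d_i))$. So \eqref{eq:phi} defines a morphism $\phi\colon A\to B$. Let $\cX_A\subseteq A\times P$ be the pullback of $\cX$.

For $I\subseteq J$, define a locally closed subset of $\cX_A$ by
\[ H_I\coloneqq\{(a,x)\mid M(x)=0,\quad G_i(x)\neq0\text{ for all }i,\quad L_\alpha(x)=0\text{ for all }\alpha\in I\}. \]
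Let $\Omega\subseteq A\times P$ be the open set where all $G_i(x)$ and all $L_\alpha(x)$ are nonzero. On $\Omega$, every matrix in \eqref{eq:phi} is invertible at $x$. Therefore
\[ H^\circ\coloneqq H_\emptyset\cap\Omega=\cX_A\cap\Omega . \]
Applying \eqref{eq:cech} to the closed sets $\{L_\alpha(x)=0\}$ and tensoring with $\Z_{H_\emptyset}$, we get maps of complexes
\begin{equation}\label{eq:L}
\Z_{H^\circ}\longrightarrow\cL^\bullet\longleftarrow\Z_{H_J}[-\delta],\qquad\cL^k=\bigoplus_{|I|=k}\Z_{H_I}.
\end{equation}
The first is a quasi-isomorphism, and together they define $\partial\colon\Z_{H_J}[-\delta]\to\Z_{H^\circ}$.

Let $A^\circ\subseteq A$ be the open set where no $L_\alpha$ is the zero form, and put
\[ \cQ'\coloneqq\phi^*\cQ\otimes\Z_{A^\circ}. \]
If a complex vanishes outside $A^\circ$, then every morphism from it to $\phi^*\cQ$ lifts uniquely to $\cQ'$. This applies to $R\pi_*\Z_{H^\circ}$. So the composite
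\[ R\pi_*\Z_{H^\circ}\longrightarrow R\pi_*\Z_{\cX_A}\xrightarrow{\ \phi^*\xi\ }\phi^*\cR[-2]\longrightarrow\phi^*\cQ[-2] \]
has a unique lift
\[ \eta\in\Hom(R\pi_*\Z_{H^\circ},\cQ'[-2])=\Hom(\Z_{H^\circ},\pi^*\cQ'[2m-2]). \]
We write $\res(\eta)=\eta\circ\partial$ for its residue.

\begin{proposition}\label{prop:reduction}
If $\res(\eta)=0$, then $[C]\in d_1\cdots d_r\,h^r\cdot H^{2n-2}(P,\Z)$.
\end{proposition}

\begin{proof}
Let $A^1\subseteq A$ be the locus where all $u_j$ are the identity. Then $A^1\times P$ is a direct sum of vector bundles, with coordinates $L_\alpha$, over the space of tuples $(z,G,M,x)$. The sheaf $\Z_{H_\emptyset}$ is pulled back from that space. On $A^1$, scaling $L_{(j,i)}$ scales the $i$-th entry of $\phi$ and fixes the others. By Lemma~\ref{lem:Q}, the restriction of $\pi^*\cQ'$ is therefore conic in each $L_\alpha$. It vanishes where $L_\alpha=0$ by definition. So Lemma~\ref{lem:residue} shows that $\eta$ restricts to zero on $A^1\times P$.

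Define a continuous map $\theta\colon E\to A^1\times P$ by sending $(z,v)$ to the point with base point $z$ and
\[ L_\alpha=\ell_z,\qquad G_i=\ell_z^{e_i},\qquad M=v\otimes\ell_z,\qquad x=z. \]
Its image lies in $\Omega$, and its composite with $\phi\times\mathrm{id}_P$ is $(z,v)\mapsto(\nu(z,v),z)$. Hence $\theta^*\eta$ is the image of $\xi_E$ in $H_P^{2m-2}(E,\nu^*\cQ)$. This image is thus zero, and Proposition~\ref{prop:criterion} applies.
\end{proof}

\subsection{The residue of an algebraic class}

The next proposition is where we use that $\xi$ is the class of a family of algebraic curves.

\begin{proposition}\label{prop:algebraic}
The morphism $\res(\eta)\colon R\pi_*\Z_{H_J}[-\delta]\to\cQ'[-2]$ factors through $(\tau_{\ge2}R\pi_*\Z_{H_J})[-\delta]$.
\end{proposition}

\begin{proof}
Let $W_A=W\times_BA$ and $\cC_A=\cC\times_BA$. We have proper maps
\[ f\colon W_A\to A,\qquad\varpi\colon\cC_A\to W_A,\qquad\mu\colon\cC_A\to A\times P, \]
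with $\pi\mu=f\varpi$. The fibers of $\varpi$ have complex dimension one, so $R^b\varpi_*=0$ for $b>2$. For a sheaf $\cG$ on $A\times P$, put $\Phi(\cG)=R^2\varpi_*\mu^*\cG$. For a bounded complex $\cG^\bullet$, let $\Phi(\cG^\bullet)$ be obtained by applying $\Phi$ to each term. There is a morphism
\[ \kappa_{\cG^\bullet}\colon\ R\pi_*\cG^\bullet\longrightarrow Rf_*R\varpi_*\mu^*\cG^\bullet\longrightarrow Rf_*\Phi(\cG^\bullet)[-2], \]
natural for maps of complexes. To construct the second arrow, apply $\varpi_*$ to the Godement resolution of each $\mu^*\cG^k$, and truncate each column of the resulting double complex by $\tau_{\ge2}$.

By \eqref{eq:factor} and proper base change, $\phi^*\xi$ factors through $\kappa_{\Z_{\cX_A}}$. By naturality, the morphism $R\pi_*\Z_{H^\circ}\to\phi^*\cQ[-2]$ factors through $\kappa_{\Z_{H^\circ}}$. The target of $\kappa_{\Z_{H^\circ}}$ vanishes outside $A^\circ$, because $f$ and $\varpi$ are proper. By the uniqueness of lifts to $\cQ'$, the morphism $\eta$ factors through $\kappa_{\Z_{H^\circ}}$ as well.

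We claim that $\Phi(\Z_{H^\circ})\to\Phi(\cL^\bullet)$ is a quasi-isomorphism. Let $w\in W_A$ lie over $a\in A$, and let $C_w\subseteq\{a\}\times P$ be the corresponding subscheme. Choose a general point $x_\Gamma$ on each one-dimensional irreducible component $\Gamma$ of $C_w$. If $H$ is $H^\circ$ or one of the $H_I$, then
\[ \Phi(\Z_H)_w\ =\ H^2_c(C_w\cap H,\Z)\ =\ \bigoplus_\Gamma(\Z_H)_{x_\Gamma}, \]
compatibly with the maps in \eqref{eq:L}. So the stalk at $w$ of our map is a direct sum of stalks of the quasi-isomorphism $\Z_{H^\circ}\to\cL^\bullet$. This proves the claim.

Now apply the naturality of $\kappa$ to the two maps in \eqref{eq:L}. By the claim, $\kappa_{\Z_{H^\circ}}\circ\partial$ factors through $Rf_*\Phi(\Z_{H_J})[-2-\delta]$. Hence so does $\res(\eta)$. That complex is concentrated in degrees $\ge2+\delta$, and the proposition follows.
\end{proof}

\subsection{The key vanishing}

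For $S\subseteq J$, let $Y_S\subseteq Y$ be the subbundle on which $L_\alpha$ is the zero form for all $\alpha\in S$. Put $A_S=\rho^{-1}(Y_S)$. The next proposition improves the bound of Lemma~\ref{lem:depth} by $|S|$, for sheaves that do not depend on the $u_j$.

\begin{proposition}\label{prop:gain}
Let $\cG$ be a sheaf on $Y_S$ that vanishes outside a Zariski closed subset of codimension at least $c$. Then
\[ \Ext^i_{A_S}(\rho^*\cG,\phi^*\cQ|_{A_S})=0\qquad\text{for } i<c+|S|-\epsilon. \]
\end{proposition}

\begin{proof}
Cover the base $P$ of $Y_S$ by finitely many Zariski open sets on which $\mathcal O(1)$ is trivial. By the \v Cech spectral sequence, it suffices to prove the vanishing over each of their intersections. So we may assume that $E$ is trivialized and that $A_S=Y_S\times(\GL_r)^d$.

Let $s_j$ be the number of indices $i$ with $(j,i)\in S$, so that $\sum_js_j=|S|$. If some $s_j=r$, then $\phi=0$ on $A_S$, and we are done because $\cQ_0=0$. Assume that all $s_j<r$. On $A_S$, the product $D_ju_j$ does not involve the rows $i$ of $u_j$ with $(j,i)\in S$. Let $R_j$ be the vector space of $(r-s_j)\times r$ matrices. The locus $\Delta_j\subseteq R_j$ of matrices of non-maximal rank has codimension $s_j+1$. Deleting the unused rows factors $\phi|_{A_S}$ as
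\[ A_S\ \xrightarrow{\ \beta\ }\ U\coloneqq Y_S\times\prod_{j=0}^{d-1}(R_j\setminus\Delta_j)\ \subseteq\ T\coloneqq Y_S\times\prod_{j=0}^{d-1}R_j\ \xrightarrow{\ \psi\ }\ B, \]
where $\psi$ is given by the formula \eqref{eq:phi}. We write $\cG$ also for its pullbacks to $U$ and $T$.

The morphism $\psi$ is linear in each factor $R_j$. By Lemma~\ref{lem:Q}, the complex $\psi^*\cQ$ is conic in each $R_j$ and vanishes where the $R_j$-coordinate is zero. Lemma~\ref{lem:residue} gives
\[ \Ext^i_U(\cG,\psi^*\cQ)\ \cong\ \Ext^{i+d}_T\big(\cG\otimes\Z_{Y_S\times\prod_j\Delta_j},\ \psi^*\cQ\big). \]
The first argument on the right vanishes outside a closed subset of $T$ of codimension at least
\[ c+\sum_{j=0}^{d-1}(s_j+1)=c+|S|+d. \]
By Lemmas~\ref{lem:Q} and~\ref{lem:depth}, it follows that $\Ext^i_U(\cG,\psi^*\cQ)=0$ for $i<c+|S|-\epsilon$.

Finally, $\beta$ is a principal bundle under a connected group that is homotopy equivalent to $\prod_j\GL_{s_j}$. So the sheaves $R^b\beta_*\Z$ are constant and free of finite rank. By the projection formula for this fiber bundle, $R\beta_*\beta^*(\psi^*\cQ|_U)$ is an iterated extension of finitely many complexes $\psi^*\cQ|_U[-b]$ with $b\ge0$. The proposition follows by adjunction.
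\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

The relative Hilbert scheme has countably many irreducible components, and each has closed image in $B$. So Theorem~\ref{thm:C} is a consequence of the following statement.

\begin{theorem}\label{thm:family}
In Situation~\ref{sit}, if $\epsilon<\delta-2n+2$, then $[C]\in d_1\cdots d_r\,h^r\cdot H^{2n-2}(P,\Z)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:reduction} we must show that $\res(\eta)=0$. The definition of $H_J$ does not involve the $u_j$. So by proper base change, $R^b\pi_*\Z_{H_J}=\rho^*\cG^b$ for a sheaf $\cG^b$ on $Y$. By Proposition~\ref{prop:algebraic}, it is enough to prove that
\[ \Ext^{\delta+b-2}(\rho^*\cG^b,\cQ')=0\qquad\text{for all }b\ge2. \]
Applying \eqref{eq:cech} to the closed sets $\{L_\alpha=0\}\subseteq A$ shows that $\cQ'$ is an iterated extension of the complexes $\phi^*\cQ\otimes\Z_{A_S}[-|S|]$, for $S\subseteq J$. We are thus reduced to proving
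\begin{equation}\label{eq:goal}
\Ext_{A_S}^{\delta+b-2-|S|}\big(\rho^*(\cG^b|_{Y_S}),\ \phi^*\cQ|_{A_S}\big)=0\qquad\text{for all }b\ge2\text{ and }S\subseteq J.
\end{equation}

For $y\in Y_S$, let $\Lambda_y\subseteq P$ be the common zero locus of the entries of $M$ and of the $L_\alpha$ with $\alpha\notin S$. These are $\delta-|S|+r$ linear forms. The stalk $\cG^b_y$ is the group $H^b_c$ of an open subset of $\Lambda_y$. So $\cG^b|_{Y_S}$ vanishes outside the closed set
\[ Z=\{y\in Y_S\mid 2\dim\Lambda_y\ge b\}. \]
Since $\mathcal O(1)$ separates points, the incidence variety
\[ \{(y,x,x')\mid x,x'\in\Lambda_y,\ x\ne x'\} \]
has dimension $\dim Y_S+2m-2(\delta-|S|+r)$. Its fiber over any $y\in Z$ is nonempty of dimension at least $b$, because $b>0$. Hence
\[ \codim_{Y_S}Z\ \ge\ 2(\delta-|S|-n)+b. \]
By Proposition~\ref{prop:gain}, the Ext groups between the two arguments in \eqref{eq:goal} vanish in all degrees less than
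\[ 2\delta-|S|-2n+b-\epsilon\ =\ (\delta+b-2-|S|)+(\delta-2n+2-\epsilon). \]
The last summand is positive by hypothesis. This proves \eqref{eq:goal}.
\end{proof}

\section{Complete intersections in projective space}\label{sec:projective}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Since $\delta\ge r(d-1)$, the displayed bound on the $d_i$ implies $\delta\ge2n-1$. When $\delta\ge 2n-1$, the exceptional subvarieties in Theorem~\ref{thm:C} for $P=\PP^{n+r}$ have positive codimension. This gives the divisibility statement.

Integral curves in $\PP^{n+r}$ of degree less than $d_1\cdots d_r$ have only finitely many Hilbert polynomials. So they occur in only finitely many components $W$ of the relative Hilbert scheme. Their degrees are not divisible by $d_1\cdots d_r$, so by Theorem~\ref{thm:family} none of these components dominates $B$. This proves the inequality for general $X$.
\end{proof}

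For the converse we use the classical existence theorem for linear subspaces \cite[Th\'eor\`eme 2.1]{DM98}. It says that a complete intersection of multidegree $(d_1,\dots,d_r)$ in $\PP^m$ contains a $k$-plane if
\[ m-r\ge2k\qquad\text{and}\qquad(k+1)(m-k)\ge\sum_i\binom{d_i+k}{k}. \]
In particular, a complete intersection of dimension $n\ge2$ contains a line if $\sum_i(d_i-1)\le2n-2$. Likewise, every cubic hypersurface in $\PP^6$ contains a plane.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In case (a) we have $\sum_i(d_i-1)=\delta\le 2n-2$, so $X$ contains a line.

For the other cases we make the following observation. Suppose that one of the $r$ equations of $X$, of degree $d$, vanishes on a linear space $\Lambda\cong\PP^r$. Then $X\cap\Lambda$ is cut out in $\Lambda$ by the remaining $r-1$ equations. Its components have positive dimension and, by B\'ezout's inequality, degree at most $(\deg X)/d$. Slicing one of them gives a curve of degree less than $\deg X$.

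In case (b), put $a=\lfloor t/2\rfloor$. The inequality $\delta=2r-t\le2n-2$ gives $n+r+1\le2n+a$. The quadrics of corank at least $a$ have codimension $\binom{a+1}{2}$ in the projective space of all quadrics. For $t\le 5$ we have $\binom{a+1}2\le t-1$. So some nonzero linear combination of the $t$ quadratic equations has rank at most $2n$, and we may take it as one of the equations of $X$. It vanishes on a linear space of codimension $n$, and the observation applies.

In case (c) we have $\delta=t(d-1)+(r-t)d\le6$. If $r=t$, we are in case (a). If $r>t$ and $d=2$, then $t\le4$ and we are in case (b). The only other possibility is $d=3$, $t=1$, $r=2$. Then $\delta=5$, so $n=4$. The cubic equation vanishes on a plane in $\PP^6$, and the observation applies again.

Finally, put $N=1+\lceil(2n-1)/r\rceil$. By Theorem~\ref{thm:A}, the bound $\deg C\ge\deg X$ holds on a general $X$ whenever all $d_i\ge N$. If $N\ge3$, it fails for the multidegree $(N-1,\dots,N-1)$, by (a). If $N=2$, it fails for the multidegree $(2,1,\dots,1)$. So $N$ cannot be lowered.
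\end{proof}

\section{Complements and further questions}\label{sec:complements}

\subsection{Subvarieties of higher dimension}\label{sec:subvarieties}

Each additional equation of degree greater than $d$ increases $\delta$ by $d$. For this reason Theorem~\ref{thm:A} gives much more for higher-dimensional subvarieties than slicing by hyperplanes would.

\begin{theorem}\label{thm:subvarieties}
Let $X\subseteq\PP^{n+r}$ be a very general complete intersection of dimension $n$, and let $1\le k\le n$. If
\[ \delta+(k-1)d\ \ge\ 2(n-k)+1, \]
then $\deg X$ divides the degree of every $k$-dimensional subvariety of $X$. For a hypersurface of degree $d$, the condition reads $k\ge(2n+2)/(d+2)$.
\end{theorem}

\begin{proof}
Let $Z\subseteq X$ have dimension $k$. Choose $k-1$ very general hypersurfaces of degree $d+1$. They cut $X$ in a very general complete intersection of dimension $n-k+1$, to which Theorem~\ref{thm:A} applies. They cut $Z$ in a one-cycle of degree $(d+1)^{k-1}\deg Z$. This number is therefore divisible by $(d+1)^{k-1}\deg X$.
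\end{proof}

If $k<n/2$, then the degree identifies $H_{2k}(X,\Z)$ with $\Z$ by the Lefschetz theorem, and every class in it is a Hodge class. In the range of Theorem~\ref{thm:subvarieties}, the algebraic classes form a subgroup of index exactly $\deg X$. For example, the integral Hodge conjecture fails for surfaces on a very general quartic fivefold, and for four-dimensional cycles on a very general cubic ninefold.

\subsection{The exceptional locus}

Suppose that $P=\PP^{n+r}$ with $n\ge2$, that the $d_i\ge2$ differ by at most one, and that $\delta\ge2n-1$. The complete intersections containing a line form a locus of codimension
\[ \sum_i(d_i+1)-2(n+r-1)\ =\ \delta-2n+2, \]
by \cite{BCFS20}. So the codimension bound in Theorem~\ref{thm:C} is attained for all these multidegrees.

\subsection{Questions}\label{sec:questions}

Theorems~\ref{thm:A} and~\ref{thm:B} determine the uniform threshold. They leave open some multidegrees with $n\ge5$ whose entries differ by two or more. One example is that of fivefolds of type $(2,2,2,2,2,2,e)$ with $e\ge4$.

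\begin{question}
Suppose that $n\ge5$, all $d_i\ge2$, and $\delta\le2n-2$. Does a very general $X$ always contain a curve whose degree is not divisible by $\deg X$?
\end{question}

Our argument sees only the cohomology class of a curve, so it does not describe the curves of minimal degree. The following refines a question from \cite[\S6.4]{CCZ24}. For $r=1$ it is answered affirmatively in \cite{CY25}.

\begin{question}
If $X$ is general and $\delta\ge2n-1$, is every curve of degree $\deg X$ on $X$ a linear section?
\end{question}

\end{document}
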